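# RECOVERING ALGEBRAIC DRUMS FROM THEIR HEAT INVARIANTS

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION

**1.1.** The Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of a bounded plane domain $\Omega$ with smooth boundary determine the coefficients of the expansion
$$\sum_i e^{-\lambda_i t}\sim\sum_{k\ge0}a_k(\Omega)\,t^{k/2-1}\qquad(t\to0^+),$$
called the *heat invariants* of $\Omega$. The first two are multiples of the area and of the perimeter, and they suffice to recognize a disc. Kac [K] asked whether the spectrum always determines $\Omega$ up to congruence. Gordon, Webb and Wolpert [GWW] found polygonal counterexamples. For smooth boundaries the problem is open (see [CK] for a recent account).

The main positive results for smooth domains require symmetry or closeness to a disc. Zelditch [Z] proved that analytic domains with an axis of symmetry, subject to some generic conditions, are distinguished from one another by their spectra. Hezari and Zelditch did the same for centrally symmetric domains [HZ1], and showed that ellipses of small eccentricity are determined among all smooth domains [HZ2]. For closed hyperbolic surfaces there is a theorem needing no such hypothesis: by Wolpert [W], the general surface of each genus is determined by its spectrum.

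Plane domains also have a natural sequence of finite-dimensional moduli spaces. Call $\Omega$ an *algebraic domain of degree at most $d$* if it is bounded and connected, and its boundary is smooth and lies on a real algebraic curve of degree at most $d$. Every bounded domain with smooth boundary is a $C^\infty$ limit of algebraic ones. The counterpart of Wolpert's theorem would be a positive answer to the following case of Kac's problem.

**Question** (1st form): *Does the spectrum determine the general algebraic domain of degree $d$, among all algebraic domains of degree at most $d$?*

For $d\ge3$ such a domain has no symmetry, and for $d\ge4$ it may be non-convex or have holes. Algebraic domains form a meagre set among smooth ones, so a statement generic in the sense of Baire would not decide the question. They can be recovered from finitely many moments [LP] or polarization tensors [APST], but those data are not spectral.

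The heat invariants of an algebraic domain are periods of meromorphic differentials on a double cover of its complexified boundary. This leads to a sharper question, of Torelli type.

**Question** (2nd form): *Do finitely many of these periods suffice?*

**1.2.** For $d=2$ the answer is elementary, because among ellipses of given area the perimeter increases with the eccentricity. For larger $d$ one needs at least $N-3$ invariants, where $N=d(d+3)/2$ is the dimension of the space of plane curves of degree $d$. Apart from the first few, heat invariants are not known explicitly. We prove that $N$ of them are enough (see 5.2.1).

**THEOREM.** *For every $d\ge3$ there are $N=d(d+3)/2$ heat invariants which determine the general algebraic domain of degree $d$, up to congruence, among all algebraic domains of degree at most $d$. In particular the Dirichlet spectrum does so.*

Here "general" means outside a closed nowhere dense set of measure zero. The competing domain is subject to no such condition, and its boundary may lie on a singular or reducible curve. The proof identifies neither the exceptional set nor the indices of the invariants, and it does not cover competitors of degree greater than $d$.

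As in [W], the main task is to show that a local analytic map of the moduli space which preserves the invariants is trivial. In Section 3 we flatten the curve onto a line and let two vertical tangents collide at a flex. This shows that many heat invariants have linearly independent integrands in cohomology. The Ax–Schanuel theorem then forces the local map to be algebraic up to similarities, so that we can use monodromy (Section 5). The periods of the area form show that the map respects affine equivalence. Within an affine class the periods of arc length finish the proof (Section 4).

## 2. PRELIMINARIES

**2.1.** We first recall the transcendence theorem that we need. Let $Z$ be a smooth irreducible complex variety and $\mathcal H$ a polarized variation of integral Hodge structures on $Z$. The associated flat bundle has a canonical algebraic structure, which for a family of curves comes from de Rham cohomology. Let $H$ be its fibre at a base point, and let $G\subset GL(H)$ be the Zariski closure of the monodromy group. Assume that $G$ is connected. The isomorphisms $H\to\mathcal H_z$ given by an element of $G$ followed by parallel transport form an algebraic $G$-torsor $\mathcal P\to Z$, the *period torsor*.

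The following form of the Ax–Schanuel theorem is contained in the main theorem of Bakker and Tsimerman [BT]; see also [BCFN], Theorem A.

**Theorem 2.1.1.** *Let $C\subset Z$ be a germ of complex submanifold which is Zariski dense in $Z$. Then its lift to $\mathcal P$ by parallel transport has Zariski closure of dimension at least $\dim C+\dim G$.*

We shall often use the fact that a dominant morphism of smooth irreducible varieties maps the fundamental group onto a subgroup of finite index.

**2.2.** Orient $\partial\Omega$ so that $\Omega$ lies on the left. Let $s$ be arc length, $\kappa$ the curvature, and $\kappa_i=d^i\kappa/ds^i$. Give $\kappa_i$ weight $i+1$.

By a theorem of Melrose ([M]; see also [HaZ], 1.1), for $j\ge1$ the invariant $a_{2j+1}$ is a nonzero universal multiple of $\int_{\partial\Omega}P_j\,ds$, where $P_j$ is the sum of $\kappa_{j-1}^2$ and a universal polynomial in $\kappa_0,\dots,\kappa_{j-2}$. Dilating $\Omega$ by $\lambda$ multiplies $a_{2j+1}$ by $\lambda^{1-2j}$, so monomials of weight other than $2j$ can be discarded. Thus
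$$P_j=\kappa_{j-1}^2+(\text{terms of weight }2j\text{ and degree at least }3).\tag{1}$$
We put $P_0=1$ and $\omega_j=P_j\,ds$. Nothing else about the Laplacian will be used.

**2.3.** From now on $d\ge3$ and $n=d(d-1)$. Let $X\in\mathbb P^N$ be a smooth complex curve of degree $d$, transverse to the line at infinity, with affine equation $f(x,y)=0$. The slope
$$\gamma=dy/dx=-f_x/f_y:\ X\to\mathbb P^1$$
has degree $n$. It is ramified at the flexes and at the $d$ points at infinity.

Let $V\subset\mathbb P^N$ be the set of such curves for which $\gamma$ is simply branched, that is, every fibre has at least $n-1$ points. This set is Zariski open and invariant under affine maps. It is nonempty: take a curve with ordinary flexes and distinct flex tangents, and choose a general line as the line at infinity. For $X\in V$ the monodromy group of $\gamma$ is transitive and generated by transpositions, so it is $S_n$. Let $U\subset V$ be the open subset where $\pm i$ are not branch values of $\gamma$.

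Let $\mathcal D$ be the set of algebraic domains whose boundary lies on a real curve of $U$. Such a boundary is a union of ovals, and ovals persist under small deformations. So $\mathcal D$ is a real analytic manifold of dimension $N$, locally isomorphic to $U(\mathbb R)$. A *general algebraic domain of degree $d$* means a general point of $\mathcal D$.

The group $E$ of orientation-preserving motions acts on $\mathcal D$. The stabilizers are finite, because a smooth curve of degree at least $3$ has finitely many projective automorphisms. A *slice* is an analytic submanifold of $\mathcal D$ of dimension $N-3$ transverse to the $E$-orbits.

For a finite set $J$ of positive integers put
$$\Phi_J(\Omega)=\Big(\operatorname{area}(\Omega),\ \Big(\int_{\partial\Omega}\omega_j\Big)_{j\in J\cup\{0\}}\Big).$$
Up to nonzero constants, this is a list of $|J|+2$ heat invariants.

**Definition.** A domain $\Omega\in\mathcal D$ has the *heat-property* with respect to $J$ if every algebraic domain $\Omega'$ of degree at most $d$ with $\Phi_J(\Omega')=\Phi_J(\Omega)$ is congruent to $\Omega$.

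## 3. THE PERIODS OF AN ALGEBRAIC DOMAIN

**3.1.** For $X\in U$ let $Y\to X$ be the double cover $\sigma^2=1+\gamma^2$. It is branched at the $2n$ points where $\gamma=\pm i$. The formulas
$$ds=\sigma\,dx,\qquad \kappa\,ds=\frac{d\gamma}{1+\gamma^2}$$
turn each $\omega_j$ into a meromorphic differential on $Y$.

Let $H_X\subset H_1(Y,\mathbb C)$ be the anti-invariant part for the covering involution. By the Hurwitz formula
$$\dim H_X=3d^2-5d\ge12.$$
These symplectic spaces form a polarized variation of Hodge structures $\mathcal H$ on $U$.

**Lemma 3.1.1.** *Each $\omega_j$ is anti-invariant and has no residues. Hence it defines an element of $H_X^*$, which depends algebraically on $X$.*

*Proof.* The involution changes the signs of $\kappa$ and $ds$. It therefore multiplies a monomial of weight $w$ by $(-1)^w$, and $\omega_j$ is anti-invariant. In particular $\omega_j$ has no residue at a ramification point.

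Away from the ramification points $\kappa\,ds$ is holomorphic. At finite unramified points $ds$ has neither zeros nor poles, so $\omega_j$ is holomorphic there. At a point at infinity $ds$ has a double pole, so every $\kappa_i$ vanishes at least twice and $\omega_j$ is holomorphic for $j\ge1$. To treat $\omega_0$ at such a point, we may assume that $\gamma$ is finite there, after exchanging $x$ and $y$. Then $x$ has a simple pole, and $d\sigma$ vanishes because $\gamma$ is ramified. So $\sigma\,dx$ has no residue. ∎

If $\Omega\in\mathcal D$ has boundary on $X$, lift $\partial\Omega$ to $Y$ so that $ds>0$, and let $\delta_\Omega\in H_X$ be the anti-invariant part of this cycle. Then
$$\int_{\partial\Omega}\omega_j=\int_{\delta_\Omega}\omega_j .$$
Since the perimeter is positive, $\delta_\Omega\ne0$.

The four-dimensional group $K=\mathbb C^2\rtimes(SO_2(\mathbb C)\times\mathbb C^*)$ acts on $U$ by similarities. We call the $\mathbb C^*$-component $\lambda$ of an element its *ratio*. The action lifts to the curves $Y$ in such a way that $ds$ is multiplied by $\lambda$. Then $\omega_j$ is multiplied by $\lambda^{1-2j}$.

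**3.2.** The monodromy of $\mathcal H$ is already as large as possible on the linear images of a single curve.

**Lemma 3.2.1.** *Let $X\in V$, let $B$ be the set of branch values of $\gamma$, and fix $b\in\mathbb C\setminus B$. As $a$ varies in $\mathbb C\setminus(B\cup\{b\})$, the monodromy on the anti-invariant homology of the double covers $\sigma^2=(\gamma-a)(\gamma-b)$ is Zariski dense in the symplectic group. The same holds for the monodromy of $\mathcal H$ on $U$.*

*Proof.* Make a linear change of coordinates sending the slope $b$ to $\infty$. The family becomes $\sigma^2=\gamma-a$, up to a factor depending only on $a$. That factor changes the monodromy by signs, which do not affect density.

Off $B$ write $\gamma_*\mathbb C=\mathbb C\oplus F$. The local system $F$ is the standard representation of $S_n$, so it is irreducible of rank greater than one. Let $\mathcal L_a$ be the rank one local system with monodromy $-1$ at $a$ and at $\infty$. It has no cohomology, so the anti-invariant cohomology of the cover is
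$$H^1\big(\mathbb P^1,\ \iota_*(F\otimes\mathcal L_a)\big),$$
where $\iota$ is the inclusion of the complement of the singular points. As $a$ varies this is the middle convolution of $F$ with the quadratic character ([Ka], 2.8.5). The middle convolution of an irreducible local system of rank greater than one is irreducible ([Ka], 2.9.8 and 3.3.3).

The monodromy group is generated by loops around the points of $B$. At each such point the cover acquires a single node, so the loop acts by a transvection $c\mapsto c\pm(c\cdot v)v$. An irreducible Lie subalgebra of $\mathfrak{sp}$ generated by maps $c\mapsto(c\cdot v)v$ is all of $\mathfrak{sp}$ ([D2], 5.11). This proves the first assertion.

If $A\in GL_2(\mathbb C)$ pulls $dx^2+dy^2$ back to $(dy-a\,dx)(dy-b\,dx)$, then our cover is the curve $Y$ attached to $AX\in U$. The variety of such matrices dominates the $a$-line, and the second assertion follows. ∎

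**3.3.** Next we need a weak Torelli theorem for $\mathcal H$.

**Lemma 3.3.1.** *Let $T$ be an irreducible variety and $T\to U$ a morphism along which the Hodge structure $\mathcal H$ is locally constant. Then the image of $T$ lies in finitely many $K$-orbits.*

*Proof.* Write the branch divisor of $Y\to X$ as $D=D_++D_-$, where $D_\pm=\gamma^{-1}(\pm i)$. The cover is defined by the square root $\mathcal O_X(d-1)$ of $\mathcal O_X(D)$.

On the deformation space of $(X,D)$, the codifferential of the period map of $H_X$ is the multiplication map
$$\operatorname{Sym}^2H^0\big(\Omega^1_X(d-1)\big)\to H^0\big((\Omega^1_X)^{\otimes2}(D)\big)$$
([LO], Section 4). In our case this is $\operatorname{Sym}^2H^0(\mathcal O_X(2d-4))\to H^0(\mathcal O_X(4d-8))$, which is onto because $X$ is a plane curve. So the period map is an immersion, and the isomorphism class of $(X,D)$ is constant on $T$.

There are finitely many ways to split $D$. The relation $\mathcal O_X(D_+)\cong\mathcal O_X(d-1)$ then leaves finitely many choices for $\mathcal O_X(1)$, hence for the embedding up to projective equivalence. Each circular point at infinity is recovered as the common point of the tangent lines along $D_+$ or $D_-$. Finally, a projectivity fixing both circular points comes from $K$. ∎

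**3.4.** The area is the period of $x\,dy$ on the class $m_\Omega$ of $\partial\Omega$ in $M_X=H_1(X\cap\mathbb C^2,\mathbb C)$. The study of areas through monodromy goes back to Newton; see [V]. By the *equiaffine group* we mean the group of affine maps of determinant one.

**Lemma 3.4.1.** *Let $\Omega\in\mathcal D$ have boundary on $X$.*

*(a) The orbit of $m_\Omega$ under any subgroup of finite index of $\pi_1(U)$ spans $M_X$.*

*(b) A tangent vector to $U$ at $X$ which annihilates all periods of $x\,dy$ is tangent to the equiaffine orbit of $X$.*

*Proof.* (a) We first show that $m_\Omega$ is nonzero in $H_1(X,\mathbb C)$. If $\partial\Omega$ omits a component of $X(\mathbb R)$, then $X\setminus\partial\Omega$ is connected, so the ovals of $\partial\Omega$ are independent in homology. Otherwise $f$ has constant sign on $\Omega$. The holomorphic differential $dx/f_y$ then has period $\pm\int_{\partial\Omega}ds/|\nabla f|\neq0$.

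The affine curve is diffeomorphic to the Milnor fibre of the leading form of $f$. Hence $M_X$ has a basis of vanishing cycles with connected intersection graph ([AGV], Chapters 2 and 3). Their transvections arise by varying the lower-order terms of $f$, so they lie in the monodromy group.

A subgroup of finite index contains a power of each of these transvections. So a subspace invariant under it which contains $m$ also contains every vanishing cycle $v$ with $m\cdot v\ne0$. For $m=m_\Omega$ there is at least one such $v$, and connectedness gives all the others.

(b) Represent the vector by a variation $h$ of $f$, of degree at most $d$. The derivatives of the periods of $x\,dy$ are, up to sign, the periods of $h\,dx/f_y$. So $h\,dx/f_y=dq$, with $q$ regular on the affine curve.

At each point at infinity $dx/f_y$ vanishes to order $d-3$. Hence $q$ has poles of order at most two, and it is a polynomial of degree at most two. It follows that $h\equiv q_xf_y-q_yf_x$ modulo $f$. This is the variation of $f$ along the affine, divergence-free vector field $(-q_y,q_x)$. ∎

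**3.5.** We now show that many of the classes $\omega_j$ are independent. We begin with their limits when the curve is flattened onto a line.

Choose $X\in V$ such that $\infty$ is not a branch value of $\beta=dx/dy$. For $u\in\mathbb C$ not a branch value, put
$$x_u=x-uy,\qquad \Sigma_u=\beta^{-1}(u),\qquad \eta_j=\Big(\frac{d^{j+1}y}{dx_u^{\,j+1}}\Big)^2dx_u\quad(j\ge1).$$
The set $\Sigma_u$ consists of the $n$ zeros of $dx_u$. The form $\eta_j$ is holomorphic on $X\setminus\Sigma_u$, including the points at infinity.

**Lemma 3.5.1.** *For general $u$ the forms $\eta_j$ span $H^1(X\setminus\Sigma_u,\mathbb C)$, a space of dimension $2(d-1)^2-1$.*

*Proof.* Consider the matrix of periods of the $\eta_j$ on a flat basis of $H_1(X\setminus\Sigma_u)$. Its entries are holomorphic functions on the universal cover of the punctured $u$-line.

Suppose that the lemma fails. By Cramer's rule there is then a section $c(u)\not\equiv0$ of $H_1(X\setminus\Sigma_u,\mathbb C)$ which annihilates every $\eta_j$, and whose coordinates are polynomials in the periods. We shall show that $c$ is orthogonal to the whole of the dual space $H_1(X,\Sigma_u;\mathbb C)$.

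A path from $u$ to a branch value has two lifts which end at the ramification point. Together they form a class $\tau\in H_1(X,\Sigma_u)$, called a *thimble*. We call it a *flex thimble* if the ramification point is not at infinity. There are $3d(d-2)>0$ such ramification points.

*The section $c$ is orthogonal to every flex thimble.* Continue $c$ along the given path to a neighbourhood of the branch value $u_0$, and put the flex at the origin. Then $y$ is a local coordinate on $X$, and
$$x_u=\alpha y^3-(u-u_0)y+O(y^4),\qquad\alpha\ne0 .$$
Set $u-u_0=3\alpha\varepsilon^2$, $y=\varepsilon w$ and $\xi=w^3-3w$, so that $x_u=\alpha\varepsilon^3(\xi+O(\varepsilon))$.

For small $\varepsilon$, a basis of $H_1(X\setminus\Sigma_u)$ is given by the loop $\ell=\{|w-1|=1/2\}$ and a basis $e_i$ of $H_1(X\setminus\beta^{-1}(u_0))$. The $e_i$ are fixed cycles disjoint from $\tau$, and their periods are holomorphic at $\varepsilon=0$. The periods on $\ell$ are meromorphic in $\varepsilon$:
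$$\int_\ell\eta_j=\alpha^{-2j-1}\varepsilon^{-6j-1}\big(r_j+O(\varepsilon)\big),\qquad r_j=\int_\ell\Big(\frac{d^{j+1}w}{d\xi^{\,j+1}}\Big)^2d\xi .$$
The last integrand is a rational form in $w$ with poles only at $\pm1$, so $\ell$ can be moved to the imaginary axis. With $w=iv$ and $\zeta=v^3+3v$ we obtain
$$r_j=\pm i\int_{\mathbb R}\Big(\frac{d^{j+1}v}{d\zeta^{\,j+1}}\Big)^2d\zeta .$$
This is nonzero, because $v$ is a real analytic function of $\zeta$ which is not a polynomial.

Write $c=c_0\ell+\sum c_ie_i$. The coefficients are meromorphic in $\varepsilon$ and independent of $j$. If $c_0\not\equiv0$, the relations $\int_c\eta_j=0$ bound the pole order of $\int_\ell\eta_j$ independently of $j$. But that order is $6j+1$. So $c_0\equiv0$, and $c\cdot\tau=0$.

*The flex thimbles span $H_1(X,\Sigma_u;\mathbb C)$.* Their span $\Theta$ is invariant under monodromy. Its image under the boundary map is a nonzero $S_n$-invariant space of $0$-cycles of degree zero on $\Sigma_u$, so it contains all such cycles.

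Let $\tau$ be any thimble. The corresponding loop acts by a half twist:
$$\nu\mapsto\nu-\langle\partial\nu,\partial\tau\rangle\,\tau,$$
where $\langle\ ,\ \rangle$ is the standard scalar product on $\mathbb C^{\Sigma_u}$. Choosing $\nu\in\Theta$ with $\langle\partial\nu,\partial\tau\rangle\ne0$, we find $\tau\in\Theta$. The thimbles generate $H_1(\beta^{-1}(\mathbb C),\Sigma_u)$, and this group maps onto $H_1(X,\Sigma_u)$.

Thus $c\equiv0$, a contradiction. ∎

**Proposition 3.5.2.** *There is a set $J$ of $N-2$ positive integers such that the classes $\omega_j\in H_X^*$, $j\in J$, are linearly independent for general $X\in U$.*

*Proof.* We have
$$2(d-1)^2-1-(N-2)=\tfrac12(3d-2)(d-3)\ge0 .$$
So 3.5.1 gives a value $u$, a set $J$ of $N-2$ indices, and $N-2$ loops in the affine part of $X\setminus\Sigma_u$, such that the period matrix of the $\eta_j$, $j\in J$, on these loops is invertible. Rename $x_u$ as $x$.

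Let $X_\theta$ be the image of $X$ under $(x,y)\mapsto(x,\theta y)$. It belongs to $U$ for small $\theta\ne0$. Our loops lift to its double cover by taking the branch of $\sigma=(1+\theta^2(dy/dx)^2)^{1/2}$ which is close to $1$. On the lifts
$$\kappa_i=\theta\,\frac{d^{i+2}y}{dx^{i+2}}+O(\theta^3).$$
By (1) it follows that $\omega_j=\theta^2\eta_j+O(\theta^3)$. So the $\omega_j$, $j\in J$, are independent on $X_\theta$ for small $\theta\neq 0$. Independence is a Zariski open condition. ∎

We fix such a set $J$ and write $\Phi=\Phi_J$. It consists of $N$ heat invariants.

## 4. SPECIAL CASES

**4.1.** In this section we compare two domains through their linear images. For a positive definite quadratic form $Q$, the *$Q$-perimeter* of $\Omega$ is $\int_{\partial\Omega}\sqrt{Q(dx,dy)}$. If $Q=A^*(dx^2+dy^2)$, it is the ordinary perimeter of $A\Omega$.

**Proposition 4.1.1.** *If $\Omega,\Omega'\in\mathcal D$ have the same $Q$-perimeter for every $Q$, then $\Omega'$ is a translate of $\Omega$ or of $-\Omega$.*

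*Proof.* Let $X,X'$ be the two curves. Let $\mu$ be the image under $\gamma$ of the measure $|dx|$ on $\partial\Omega$. As $Q$ tends to $(dy-a\,dx)^2$, with $a$ real, the $Q$-perimeter tends to $\int|u-a|\,d\mu(u)$. The second derivative of this function of $a$ is $2\mu$. So the two domains have the same measure $\mu$.

Choose a real interval containing no branch value for either curve. On it, let $p_k(u)=(x_k(u),y_k(u))$, $1\le k\le n$, be the points of $X$ of slope $u$. The density of $\mu$ is $\sum_k\epsilon_k\dot x_k$. Here the dot denotes $d/du$, and $\epsilon_k$ is the sign of $\dot x_k$ if $p_k\in\partial\Omega$ and is zero otherwise.

The points with $\epsilon_k=1$ are the local minima of $y-ux$ on $\partial\Omega$, and those with $\epsilon_k=-1$ are the local maxima. So $\epsilon$ lies in the space $\mathbb C^n_0$ of vectors with sum zero. Moreover every oval of $\partial\Omega$ contains some $p_k$, and the density is positive. Define $p'_k,x'_k,y'_k,\epsilon'_k$ in the same way for $\Omega'$.

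The map $t\mapsto\sum t_k\dot x_k$ on $\mathbb C^n_0$ is nonzero and commutes with analytic continuation. Since $\mathbb C^n_0$ is an irreducible representation of $S_n$, the map is an isomorphism onto an irreducible space of functions. The same is true for $X'$. Both spaces contain the density of $\mu$, so they coincide.

The two monodromy homomorphisms onto $S_n$ therefore have isomorphic standard representations. Hence they differ by an automorphism of $S_n$ which preserves transpositions, and such an automorphism is inner. After renumbering the $p'_k$, the two homomorphisms are equal. Schur's lemma now gives a constant $c$ with
$$\sum t_k\dot x'_k=c\sum t_k\dot x_k\qquad(t\in\mathbb C^n_0).\tag{2}$$
In particular $\epsilon=c\,\epsilon'$, so $c=\pm1$.

The sum $\sum x_k$ is constant, by a classical theorem of Chasles. Indeed, it is a rational function of $u$ without poles, since $x$ has only simple poles and $\gamma$ is ramified at each of them. The same holds for $X'$.

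So (2) gives $\dot x'_k=c\dot x_k$ for all $k$. Since $\dot y_k=u\dot x_k$, also $\dot y'_k=c\dot y_k$. Thus $p'_k-cp_k$ is a constant vector $v$. It does not depend on $k$, because the monodromy is transitive, and it is real, because some $p_k$ and $p'_k$ are both real. Hence $X'=cX+v$. The equality $\epsilon=c\,\epsilon'$ shows that the ovals of $\partial\Omega$ correspond exactly to those of $\partial\Omega'$. ∎

**4.2.** We now allow an unknown change of the form $Q$. The positive forms of determinant one make up the hyperbolic plane $\mathfrak h$. We write them as
$$Q=\frac{(dy-a\,dx)(dy-b\,dx)}{\operatorname{Im}a},\qquad \operatorname{Im}a>0,\quad b=\bar a .$$
The hyperbolic Laplacian is $\Delta=-(a-b)^2\partial_a\partial_b$. Let $Q_0=dx^2+dy^2$. For $X\in U$ and $c\in H_X$, parallel transport of $c$ defines near $Q_0$ an analytic function
$$L_c(Q)=\int_c\sqrt{Q(dx,dy)} .$$

**Proposition 4.2.1.** *Let $\Omega,\Omega'\in\mathcal D$ have boundaries on $X,X'$. Let $\chi$ be a germ of analytic diffeomorphism of $\mathfrak h$ fixing $Q_0$. Assume that $L_{\delta_\Omega}=L_{\delta_{\Omega'}}\circ\chi$, and that for every $c\in H_X$ there is $c'\in H_{X'}$ with $L_c=L_{c'}\circ\chi$. Then $\Omega$ and $\Omega'$ are congruent.*

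*Proof.* Treat $a$ and $b$ as independent complex variables. Differentiating $\big((\gamma-a)(\gamma-b)/(a-b)\big)^{1/2}$ under the integral sign gives
$$\Delta L_c=\tfrac34L_c .\tag{3}$$
We claim that a differential operator of order at most two with analytic coefficients, which annihilates every $L_c$, is a multiple of $\Delta-\frac34$ by a function.

Regard the $L_c$ as the components of one vector-valued function $L$. For fixed $b$ near $-i$, the kernel of $c\mapsto L_c(\cdot,b)$ is invariant under monodromy in $a$ and does not contain $\delta_\Omega$. By 3.2.1 it is zero. So the components of $L$ cannot all satisfy one nontrivial linear differential equation in $a$ of order less than $12$. In other words, the vectors $\partial_a^kL$, $k\geq 0$, span a space of dimension at least $12$ over the field of meromorphic germs. The same holds with $a$ and $b$ exchanged.

After subtracting a multiple of (3), our operator gives a relation
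$$A_2\,\partial_a^2L+B_2\,\partial_b^2L+A_1\,\partial_aL+B_1\,\partial_bL+A_0L=0 .$$
If $A_2\neq0$, this relation and (3) show that the span of $L,\partial_aL,\partial_bL,\partial_b^2L$ is stable under $\partial_a$. That is impossible. So $A_2=0$, and likewise $B_2=0$. If $A_1\ne0$, the span of $L,\partial_bL$ is stable under $\partial_a$, which is again impossible. So $A_1=0$, likewise $B_1=0$, and finally $A_0=0$. This proves the claim.

By hypothesis and by (3) for $X'$, the operator $\chi^*\Delta-\frac34$ annihilates every $L_c$. So it is a multiple of $\Delta-\frac34$, and applying both operators to the constant function shows that the factor is $1$. Hence $\chi$ is an isometry fixing $Q_0$, and it is induced by an element of $O_2(\mathbb R)$.

Apply that element to $\Omega'$. The two domains then have equal $Q$-perimeters for $Q\in\mathfrak h$ near $Q_0$. By analyticity and homogeneity the same holds for every $Q$, and 4.1.1 applies. ∎

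## 5. THE MAIN RESULT

**5.1.** We first treat competitors which vary in an analytic family of maximal dimension.

**Proposition 5.1.1.** *Let $\varphi:S\to S'$ be an analytic diffeomorphism between slices such that $\Phi\circ\varphi=\Phi$. Then $\varphi(\Omega)$ is congruent to $\Omega$ for every $\Omega\in S$.*

*Proof.* Congruent pairs form a closed subset of $\mathcal D\times\mathcal D$, and the hypothesis passes to open subsets of $S$. So it suffices to find one $\Omega$ congruent to its image, and we may shrink $S$ freely.

Extend $\varphi$ to an open subset of $\mathcal D$ by setting $\varphi(e\Omega)=e\varphi(\Omega)$ for $e\in E$ near the identity. Then complexify it to a biholomorphism $\varphi:W\to W'$ between small open subsets of $U$.

The classes $\delta_\Omega$ and $m_\Omega$ extend to flat sections $\delta$ and $m$ over $W$. Similarly we have $\delta'$ and $m'$ over $W'$. For $X\in W$ and $X'=\varphi(X)$,
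$$\int_m x\,dy=\int_{m'}x\,dy,\qquad\int_\delta\omega_j=\int_{\delta'}\omega_j\quad(j\in J\cup\{0\}).\tag{4}$$

*Step 1: $\varphi$ is algebraic up to similarities.*

Let $C\subset U\times U$ be the germ formed by the pairs $(X,e\varphi(X))$, where $e$ is a complex motion near the identity. It has dimension $N+3$, and (4) holds on it. Let $Z$ be a smooth dense open subset of its Zariski closure, chosen so that the classes $\omega_j$, $j\in J$, of the first curve are everywhere independent. This is possible by 3.5.2.

Let $\mathcal H,\mathcal H'$ be the variations on $Z$ coming from the two factors. Let $G\subset Sp(H)\times Sp(H')$ be the Zariski closure of their joint monodromy. Both projections $Z\to U$ are dominant, so by 3.2.1 the group $G$ maps onto each factor.

Suppose that $G$ is the whole product. A point of the period torsor is then a triple $(z,\Pi,\Pi')$, where $\Pi:H\to\mathcal H_z$ and $\Pi':H'\to\mathcal H'_z$ are arbitrary symplectic isomorphisms. By (4), the lift of $C$ satisfies the algebraic equations
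$$\langle\omega_j,\Pi\delta\rangle=\langle\omega_j,\Pi'\delta'\rangle\qquad(j\in J).$$
The map $\Pi\mapsto\Pi\delta$ is a submersion onto $\mathcal H_z\setminus\{0\}$. So for fixed $z$ and $\Pi'$ these equations impose $N-2$ independent conditions. They therefore define a variety of dimension at most
$$2N+\dim G-(N-2)=\dim C+\dim G-1 .$$
This contradicts 2.1.1.

Hence $G$ is a proper subgroup. Since $\mathfrak{sp}$ is simple, the Lie algebra of $G$ is the graph of an isomorphism $\mathfrak{sp}(H)\to\mathfrak{sp}(H')$. Since $\mathfrak{sp}$ has no outer automorphisms, this isomorphism is induced by a linear map $H\to H'$.

Thus, on a finite étale cover of $Z$, the flat homomorphisms $\mathcal H\to\mathcal H'$ form a line. By the theorem of the fixed part ([D1], 4.1.2), this line is a rational Hodge substructure of weight zero, so it has type $(0,0)$. The two variations are therefore isomorphic on the cover. In particular $\mathcal H'$ is locally constant along the fibres of the first projection $Z\to U$. By 3.3.1, each of these fibres lies in finitely many $K$-orbits.

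Let $K$ act on the second factor of $U\times U$, and let $\widehat Z$ be the closure of $K\cdot Z$. It is irreducible of dimension $N+4$. For a general real $X_0\in W$, the first projection $\widehat Z\to U$ is smooth at $(X_0,\varphi(X_0))$. Choose a smooth irreducible locally closed subvariety $T\subset\widehat Z$ through this point which is étale over $U$, and write its points as $(X,X'')$. The map $K\times T\to\widehat Z$ is a local isomorphism at our point. So near $X_0$
$$\varphi(X)=h(X)\cdot X'',$$
where $h$ is a holomorphic function with values in $K$. Let $\lambda(X)$ be its ratio.

*Step 2: $\varphi$ respects all periods of $ds$ and of $x\,dy$.*

Use $h$ to identify the homology groups attached to $\varphi(X)$ and to $X''$. The group $\Gamma=\pi_1(T)$ then acts on the spaces $H$ and $M$ of both curves. On each of them its image has finite index in that of $\pi_1(U)$. For the second curve this holds because $K\times T\to U$ is dominant and the local systems are constant along $K$.

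After passing to a subgroup of finite index, we may assume that the Zariski closure $\overline\Gamma$ of $\Gamma$ in $Sp(H)\times Sp(H')$ is connected. It maps onto both factors, so it is semisimple.

Write $p_j$ and $p''_j$ for the periods of $\omega_j$ on the covers of $X$ and of $X''$. By (4),
$$p_j(\delta)=\lambda^{1-2j}p''_j(\delta')\qquad(j\in J\cup\{0\}).$$
Fix $j\in J$ with $j\ge2$. Analytic continuation along $g\in\Gamma$ carries $\lambda$ to a meromorphic germ $\lambda_g$ satisfying
$$\lambda_g=\frac{p_0(g\delta)}{p''_0(g\delta')},\qquad\lambda_g^{\,2j-1}=\frac{p''_j(g\delta')}{p_j(g\delta)} .\tag{5}$$

Fix a general $X$ near $X_0$. The first formula in (5) defines a rational function of $g\in\overline\Gamma$, and the second remains valid by Zariski density. Each of the four periods in (5) is the pull-back of a nonzero linear form under a smooth orbit map, so its zeros on $\overline\Gamma$ are simple. Along any divisor, the order of $\lambda_g^{\,2j-1}$ is therefore $0$ or $\pm1$. It is also divisible by $2j-1\ge3$, so it is zero. Thus $\lambda_g$ is an invertible regular function on a connected semisimple group, and hence is constant in $g$.

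So $\lambda_g=\lambda$ for every $g\in\Gamma$. The periods of $ds$ and $x\,dy$ on $\varphi(X)$ are those on $X''$ multiplied by $\lambda$ and $\lambda^2$ respectively. Continuing (4) along $g$ therefore gives, for $X$ near $X_0$ and $X'=\varphi(X)$,
$$\int_{g\delta}ds=\int_{g\delta'}ds,\qquad\int_{gm}x\,dy=\int_{gm'}x\,dy .\tag{6}$$
The vectors $g\delta$ span $H_X$ by 3.2.1. The vectors $gm'$ span $M_{X'}$ by 3.4.1(a).

*Step 3: reduction to one affine class.*

The periods of $x\,dy$ are constant along equiaffine orbits. So if $v$ is tangent to such an orbit, (6) shows that $d\varphi(v)$ annihilates every period of $x\,dy$. By 3.4.1(b), $d\varphi(v)$ is again tangent to an equiaffine orbit. These orbits all have dimension five, so $\varphi$ locally maps real equiaffine orbits diffeomorphically onto real equiaffine orbits.

Let $\Omega$ be the domain corresponding to $X_0$, and let $\Omega'=\varphi(\Omega)$. The local quotient of either orbit by $E$ is a neighbourhood of $Q_0$ in $\mathfrak h$. Since $\varphi$ commutes with $E$, it induces a germ of diffeomorphism $\chi$ of $\mathfrak h$ fixing $Q_0$. The first identity in (6) gives the hypotheses of 4.2.1. Hence $\Omega$ and $\Omega'$ are congruent. ∎

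**5.2.** It remains to deal with arbitrary competitors.

**Theorem 5.2.1.** *Let $d\ge3$ and let $J$ be as in 3.5.2. The domains of $\mathcal D$ which do not have the heat-property with respect to $J$ lie in a closed nowhere dense subset of measure zero.*

*Proof.* Let $r=\max J+1$. Let $\mathcal A$ be the set of pairs $(X,\Omega)$, where $X\in\mathbb P^N(\mathbb R)$ and $\Omega$ is a bounded domain with $C^r$ boundary contained in $X$. Every algebraic domain of degree at most $d$ occurs in $\mathcal A$, and the integrals defining $\Phi$ make sense on $\mathcal A$.

Such a domain is determined by the components of $\mathbb R^2\setminus X$ which it contains. By semialgebraic triviality, $\mathcal A$ is therefore a semialgebraic family with finite fibres over $\mathbb P^N(\mathbb R)$. The part lying over $U$ is $\mathcal D$, and so $\dim(\mathcal A\setminus\mathcal D)\le N-1$.

Volumes of the members of a semialgebraic family are definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [CLR]. Each component of $\Phi$ is an area or a difference of two areas of semialgebraic surfaces, so $\Phi$ is definable. Hence the set $\mathcal B\subset\mathcal D$ of domains without the heat-property is definable. A definable subset of $\mathcal D$ of measure zero has closure of dimension less than $N$ (see [DM] for the dimension theory used here). So it suffices to show that $\mathcal B$ has measure zero.

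The rank of $\Phi$ on $\mathcal D$ is at most $N-3$. Let $\mathcal D_1$ be the open set where equality holds. We claim that $\mathcal D_1$ is dense. Otherwise $\Phi$ has constant rank less than $N-3$ on some slice $S$. Then $S$ locally carries a nonvanishing analytic vector field whose flow $\varphi_t$ preserves $\Phi$. By 5.1.1 all the domains $\varphi_t(\Omega)$ are congruent to $\Omega$. This is impossible, since a slice meets each congruence class in a countable set.

Therefore $\mathcal A\setminus\mathcal D_1$ has dimension at most $N-1$. It is invariant under $E$, and $\Phi$ is constant on the orbits. These orbits have dimension three, except possibly when $\Omega$ is a disc or a round annulus. The exceptions contribute a set of dimension at most two to the image of $\Phi$. Since $N\ge9$, we get
$$\dim\Phi(\mathcal A\setminus\mathcal D_1)\le N-4 .$$
As $\Phi$ has rank $N-3$ on $\mathcal D_1$, it follows that for almost every $\Omega\in\mathcal D$ the whole fibre of $\Phi$ through $\Omega$ lies in $\mathcal D_1$.

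Cover $\mathcal D_1$ by countably many sets $E\cdot S_k$, where each $S_k$ is a slice on which $\Phi$ is an embedding. Suppose that $\mathcal B$ has positive measure. Then there are two of these slices, $S$ and $S'$, and a subset $\mathcal B_0\subset S$ of positive measure, with the following property: each $\Omega\in\mathcal B_0$ has the same image under $\Phi$ as some $\Omega'\in S'$ which is not congruent to it.

The analytic manifolds $\Phi(S)$ and $\Phi(S')$ have the same dimension, and both contain $\Phi(\mathcal B_0)$. So they coincide near $\Phi(\Omega)$, where $\Omega\in\mathcal B_0$ is a density point. Near $\Omega$ the map
$$\varphi=(\Phi|_{S'})^{-1}\circ\Phi|_S$$
is then an analytic diffeomorphism between slices. It preserves $\Phi$, and $\varphi(\Omega)$ is not congruent to $\Omega$. This contradicts 5.1.1. ∎

## REFERENCES

[AGV] Arnold V.I. - Gusein-Zade S.M. - Varchenko A.N.: *Singularities of Differentiable Maps*, vol. II. Birkhäuser 1988.

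[APST] Ammari H. - Putinar M. - Steenkamp A. - Triki F.: *Identification of an algebraic domain in two dimensions from a finite number of its generalized polarization tensors.* Math. Ann. 375 (2019).

[BCFN] Blázquez-Sanz D. - Casale G. - Freitag J. - Nagloo J.: *A differential approach to Ax–Schanuel, I.* arXiv:2102.03384.

[BT] Bakker B. - Tsimerman J.: *Functional transcendence of periods and the geometric André–Grothendieck period conjecture.* Forum Math. Sigma (2025); arXiv:2208.05182.

[CK] Connes A. - Khalkhali M.: *Spectral Frontiers.* arXiv:2612.00194.

[CLR] Comte G. - Lion J.-M. - Rolin J.-P.: *Nature log-analytique du volume des sous-analytiques.* Illinois J. Math. 44 (2000).

[D1] Deligne P.: *Théorie de Hodge, II.* Publ. Math. IHÉS 40 (1971).

[D2] Deligne P.: *La conjecture de Weil, I.* Publ. Math. IHÉS 43 (1974).

[DM] van den Dries L. - Miller C.: *Geometric categories and o-minimal structures.* Duke Math. J. 84 (1996).

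[GWW] Gordon C. - Webb D. - Wolpert S.: *Isospectral plane domains and surfaces via Riemannian orbifolds.* Invent. Math. 110 (1992).

[HaZ] Hassell A. - Zelditch S.: *Determinants of Laplacians in exterior domains.* Int. Math. Res. Notices (1999); arXiv:math/0002023.

[HZ1] Hezari H. - Zelditch S.: *Centrally symmetric analytic plane domains are spectrally determined in this class.* arXiv:2104.08534.

[HZ2] Hezari H. - Zelditch S.: *One can hear the shape of ellipses of small eccentricity.* Ann. of Math. 196 (2022).

[K] Kac M.: *Can one hear the shape of a drum?* Amer. Math. Monthly 73 (1966).

[Ka] Katz N.: *Rigid Local Systems.* Ann. of Math. Studies 139, Princeton 1996.

[LO] Lange H. - Ortega A.: *Prym varieties of cyclic coverings.* Geom. Dedicata 150 (2011).

[LP] Lasserre J.B. - Putinar M.: *Algebraic-exponential data recovery from moments.* Discrete Comput. Geom. 54 (2015).

[M] Melrose R.: *The inverse spectral problem for planar domains.* Proc. Centre Math. Appl. Austral. Nat. Univ. 34 (1996); and *Isospectral sets of drumheads are compact in $C^\infty$*, MSRI preprint, 1983.

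[V] Vassiliev V.A.: *Applied Picard–Lefschetz Theory.* Amer. Math. Soc. 2002.

[W] Wolpert S.: *The length spectra as moduli for compact Riemann surfaces.* Ann. of Math. 109 (1979).

[Z] Zelditch S.: *Inverse spectral problem for analytic domains, II: $\mathbb Z_2$-symmetric domains.* Ann. of Math. 170 (2009).
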